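\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\EE{{\mathbb E}}
\def\Ec{{\mathcal E}}
\def\Lc{{\mathcal L}}
\def\Zc{{\mathcal Z}}
\def\tf{{\mathfrak t}}
\def\vt{\vartheta}
\def\om{\omega}
\def\id{{\rm id}}
\def\pair#1#2{\langle #1,#2\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\el}{ell}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dlog}{dlog}

\title{Elliptic genera of Langlands dual Calabi--Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mirror Calabi--Yau varieties are expected to have the same elliptic genus up to sign. We prove this for the complete intersections defined by nef partitions in flag varieties $G/P$ of every type and dimension. The mirror is a Calabi--Yau compactification, constructed here, of a complete intersection in Rietsch's model for the Langlands dual group. The equality is a specialization of a new 3d mirror symmetry of elliptic classes.
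\end{abstract}

\maketitle

\section{Introduction}

\subsection{Elliptic genera of mirror pairs}
Let $X$ and $X^\vee$ be mirror Calabi--Yau varieties of dimension $d$. Conformal field theory predicts that their two-variable elliptic genera satisfy
\begin{equation}\label{mirror}
\Ell(X^\vee)=(-1)^d\Ell(X).
\end{equation}
This contains the mirror relation for Euler numbers and $\chi_y$-genera. For $d=12$ and $d\ge 14$ the elliptic genus is not determined by the $\chi_y$-genus \cite{BL1}. Borisov and Libgober proved \eqref{mirror} for hypersurfaces in toric varieties \cite{BL1}, and defined the elliptic genus of singular varieties \cite{BL2}.

Complete intersections in flag varieties $G/P$ are the basic non-toric examples. In type A, Batyrev, Ciocan-Fontanine, Kim and van Straten proposed mirrors for them using toric degenerations and conifold transitions \cite{BCKS1,BCKS2}. In general type, Rietsch \cite{Ri} defined a superpotential on an open Richardson variety of the Langlands dual group. Its fibers should compactify to mirrors of the anticanonical hypersurfaces of $G/P$. For Calabi--Yau compactifications in the case of projective complete intersections see \cite{PS}. We know of no earlier proof of \eqref{mirror} in all dimensions, even for Grassmannians.

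\subsection{3d mirror symmetry}
Equivariant elliptic classes depend on equivariant variables and on dynamical variables. Under 3d mirror symmetry the two kinds are exchanged, see \cite{AO,BR}. Rim\'anyi and Weber proved this symmetry for Schubert varieties of Langlands dual groups \cite{RW2}, using their recursions from \cite{RW1}; see also \cite{LZZ}. Their classes are Borisov--Libgober classes of pairs, and the dynamical variables are coefficients of boundary divisors. We show that an extension of their duality implies the classical prediction \eqref{mirror}.

\subsection{The result}
The terms of Rietsch's superpotential are indexed by a set $\mathcal D$, which also indexes a decomposition of $-K_{G/P}$ into nef classes. A partition of $\mathcal D$ into $k$ parts therefore defines two varieties of codimension $k$: a Calabi--Yau complete intersection $X\subset G/P$, and a common level set $X^\circ$ of $k$ partial superpotentials. Our main result, Theorem \ref{main}, says:

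\smallskip
\emph{$X^\circ$ is dense and open in a projective variety $X^\vee$ with canonical singularities and trivial canonical class, and \eqref{mirror} holds.}
\smallskip

This covers the anticanonical hypersurface of every $G/P$. It also covers all Calabi--Yau complete intersections in Grassmannians, in Lagrangian Grassmannians, and in $G/B$ of any type. For Calabi--Yau complete intersections that do not come from a partition of $\mathcal D$, we prove the same identity with a Landau--Ginzburg model in place of $X^\vee$ (Theorem \ref{cone} and Proposition \ref{tame}).

The proof has two new ingredients. Theorem \ref{3d} is a 3d mirror symmetry between graphs of torus actions on the flag variety of $G^\vee$ and total spaces of line bundles over Richardson varieties of $G$. Theorem \ref{LG} says that the elliptic genus of a tame graded Landau--Ginzburg model is a birational invariant. No toric degeneration is used.

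\section{Preliminaries}

Let $G$ be a simply connected semisimple complex group with Borel subgroup $B_G$, and let $H=G^\vee$ be its Langlands dual. In $H$ fix opposite Borel subgroups $B=TU$ and $B^-=TU^-$. We write $\tf$ for the Lie algebra of $T$, $\Phi_+$ for the positive roots of $H$, and $\alpha_i$ $(i\in I)$ for its simple roots. The roots of $G$ are the $\alpha^\vee$, the weights of $G$ are the cocharacters of $T$, and the Cartan subalgebra of $G$ is $\tf^*$. Let $\varpi_i$ be the fundamental weights of $G$, let $\rho^\vee=\sum\varpi_i$, and let $\rho$ be the half sum of $\Phi_+$. The Weyl group is $W$, with longest element $w_0$.

Let $L_\xi$, $L^-_\xi$, $\Lc_\xi$ be the homogeneous line bundles on $H/B$, $H/B^-$, $G/B_G$ whose fiber at the base point has weight $\xi$. If $\xi$ is not a character of $T$, equivariance is understood after passing to a tensor power. For a simple reflection $s=s_\alpha$, an \emph{$s$-line} is a fiber of the corresponding $\PP^1$-fibration of a flag variety. On an $s$-line, $L_{-\xi}$ and $L^-_\xi$ have degree $\pair\xi{\alpha^\vee}$.

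Fix an elliptic curve. Let $\vt$ be its odd theta function, in additive notation and with $\vt'(0)=1$. The function $\delta(a,b)=\vt(a+b)/\vt(a)\vt(b)$ satisfies
\begin{equation}\label{delta}
\delta(a,b)=\delta(b,a)=-\delta(-a,-b),\qquad
\delta(a,b)\delta(-a,b)=\wp(b)-\wp(a).
\end{equation}

A \emph{divisor over} a variety $V$ is a prime divisor on a resolution of $V$. A \emph{discrepancy function} on $V$ is a function on such divisors of the form
\[
A(D)=h\,(1+\ord_D\Omega)+\sum_l \gamma_l\ord_D\psi_l .
\]
Here $\Omega$ is a rational top form with values in a line bundle on $V$, the $\psi_l$ are rational sections of line bundles on $V$, and the $\gamma_l$ are linear forms in $h$ and some further (dynamical) variables. We call $A$ \emph{admissible} if no $A(D)$ is the zero form.

Take a resolution $Z\to V$ with a simple normal crossing (snc) divisor $\sum D_i$ that supports the divisors of $\Omega$ and the $\psi_l$. Put
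\begin{equation}\label{class}
\Ec(Z,A)=\prod_x x\,\delta(x,h)\prod_i\frac{\delta(D_i,A(D_i))}{\delta(D_i,h)},
\end{equation}
where $x$ runs over the Chern roots of $TZ$. For a morphism $f:Z'\to Z$ of such resolutions,
\begin{equation}\label{push}
f_*\Ec(Z',A)=\Ec(Z,A),
\end{equation}
also in torus equivariant cohomology. This is the change of variables formula of \cite{BL2,BL3,Wa} when the $A(D_i)/h$ are positive rational numbers. Both sides are meromorphic in the $A(D_i)$, so it holds for every admissible $A$.

Suppose a torus acts on these data, and $V$ is equivariantly projective over a smooth variety $M$ with an isolated fixed point $p$. With $\pi:Z\to M$ the composite, the \emph{local class} is
\begin{equation}\label{local}
E_p(V,A)=\frac{\pi_*\Ec(Z,A)|_p}{eu(T_pM)}=\sum_C\int_C\frac{\Ec(Z,A)}{eu(N_C)},
\end{equation}
where $C$ runs over the fixed components of $Z$ above $p$. It is a meromorphic function of all the variables, independent of $Z$, and multiplicative on products. It commutes with restriction to a subtorus for which $p$ stays isolated, and with specializations of the dynamical variables that keep $A$ admissible. If $M$ is a vector space with positive weights we write $E(V,A)$.

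For a projective variety $X$ of dimension $d$ with Gorenstein canonical singularities, let $A$ be $h$ times the log discrepancy, and put
\[
\el(X;h)=\int_Z\Ec(Z,A),\qquad \Ell(X)=\vt(h)^d\el(X;h).
\]
Up to a factor independent of $X$ in each dimension, $\Ell(X)$ is the elliptic genus of \cite{BL2}. By \eqref{delta}, $\el(X;-h)=(-1)^d\el(X;h)$. Suppose that $Z$ is projective and that $X\subset Z$ is cut out by sections of line bundles $M_1,\dots,M_k$, transversally to all strata of $\sum D_i$. Since $\delta(-h-x,h)\,\delta(x,h)=\vt(h)^{-2}$, adjunction gives
\begin{equation}\label{adj}
\int_Z\Ec(Z,A)\prod_{j=1}^k\delta(-h-c_1(M_j),h)=\vt(h)^{-2k}\int_X\Ec(X,A|_X),
\end{equation}
where $A|_X$ takes the value $A(D_i)$ on $D_i\cap X$.

Our resolutions are projective and, where needed, functorial \cite[Ch.~3]{K1}. A functorial log resolution of a normal pair is equivariant. Local vector fields tangent to the boundary lift to it, and the lifts are tangent to all strata of the snc divisor \cite[\S4]{GKK}.

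\section{The elliptic class of a graph and its two recursions}

For $v\in W$ let $O^v\subset H/B^-\times H/B$ be the $H$-orbit of $(B^-,vB)$. It has codimension $\ell(v)$, and its canonical bundle has weight $v\rho-\rho$ at this point. The stabilizer of the point is an extension of $T$ by a unipotent group. Hence $O^v$ carries invariant nowhere vanishing sections
\[
\psi^v_\nu\ \text{ of }\ L^-_{v\nu}\boxtimes L_{-\nu},\qquad
\Omega^v\ \text{ of }\ K_{O^v}\otimes(L^-_\rho\boxtimes L_{-\rho}),
\]
unique up to scalars. For a regular dominant weight $\nu$, the section $\psi^v_\nu$ is given by an extremal Pl\"ucker coordinate, and it vanishes on $\overline{O^v}\setminus O^v$.

Fix dominant weights $\lambda_1,\dots,\lambda_k$ of $G$. For $t\in(\CC^*)^k$ put $\lambda(t)=\prod\lambda_j(t_j)\in T$, and write $\dlog t=\bigwedge_j\dlog t_j$. Define
\[
\Gamma^v=\overline{\{(x,y,t):(\lambda(t)x,y)\in O^v\}}\subset H/B^-\times H/B\times\CC^k .
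\]
For $v=w_0$ this is the closure of the graph of a torus action, a degeneration of the diagonal as in \cite{BP}. We pull back $\psi^v_\nu$ and $\Omega^v\wedge\dlog t$ by $(x,y,t)\mapsto(\lambda(t)x,y,t)$. Using the $T$-equivariance of $L^-_\xi$, we regard them as rational sections on $\Gamma^v$ with values in the same line bundles. Put
\begin{multline*}
A^v(D)=h\big(1+\ord_D(\Omega^v\wedge\dlog t)\big)+\ord_D\psi^v_\nu\\
+\sum_j\big(\mu_j-h\pair\rho{\lambda_j}\big)\ord_Dt_j .
\end{multline*}
The middle term is linear in $\nu$. The dynamical variables are $\nu\in\tf^*$ and $\mu_1,\dots,\mu_k$.

The function $A^v$ is admissible. If some $t_j$ vanishes on $D$, then $\mu_j$ occurs in $A^v(D)$. If not, then either $\ord_D\psi^v_\rho>0$, or the center of $D$ meets $O^v\times(\CC^*)^k$ and $A^v(D)$ is a positive multiple of $h$.

The torus $T\times(\CC^*)^k$ acts on $\Gamma^v$ by $(g,\zeta)(x,y,t)=(gx,g\lambda(\zeta)y,\zeta t)$. The equivariant variables are $a\in\tf$ and $z_1,\dots,z_k$, and we set
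\[
b=a+\sum_j z_j\lambda_j .
\]
Let $E_{\sigma,\tau}(v;\nu)$ be the local class of $(\Gamma^v,A^v)$ at $(\sigma B^-,\tau B,0)$. The Bott--Samelson recursion of \cite{RW1} extends to these classes.

\begin{proposition}\label{rec}
Let $s=s_\alpha$ be a simple reflection. If $vs>v$, then
\begin{multline}\label{recy}
E_{\sigma,\tau}(v;\nu)=\delta\big(-\pair{\tau\alpha}b,\pair\nu{\alpha^\vee}\big)E_{\sigma,\tau}(vs;s\nu)\\
+\delta\big(-\pair{\tau\alpha}b,h\big)E_{\sigma,\tau s}(vs;s\nu).
\end{multline}
If $sv>v$, then
\begin{multline}\label{recx}
E_{\sigma,\tau}(v;\nu)=\delta\big(\pair{\sigma\alpha}a,\pair{v\nu}{\alpha^\vee}\big)E_{\sigma,\tau}(sv;\nu)\\
+\delta\big(\pair{\sigma\alpha}a,h\big)E_{\sigma s,\tau}(sv;\nu).
\end{multline}
Moreover $E_{\id,\id}(v;\nu)=0$ for $v\ne\id$, and
\[
E_{\id,\id}(\id;\nu)=\prod_{\beta\in\Phi_+}\delta(\pair\beta a,h)\,\delta(-\pair\beta b,h)\prod_j\delta(z_j,\mu_j-\pair\nu{\lambda_j}).
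\]
\end{proposition}

\begin{proof}
Let $vs>v$, and let $Z\to\Gamma^{vs}$ be a resolution, with coordinates $(x,y_0,t)$ on the target. Let $Z'\to Z$ be the $\PP^1$-bundle of points $y$ on the $s$-line through $y_0$. Then $(x,y,t)$ defines a resolution $Z'\to\Gamma^v$. By the uniqueness of invariant sections,
\[
\psi^v_\nu(x,y)=\psi^{vs}_{s\nu}(x,y_0)\,\psi(y_0,y),\qquad \Omega^v=\Omega^{vs}\wedge\eta .
\]
Here $\psi$ is an invariant section of $L_{s\nu}\boxtimes L_{-\nu}$, and $\eta$ is an invariant fiberwise $1$-form with values in $L_\rho\boxtimes L_{-\rho}$. They have no zeros or poles off the section $y=y_0$. Comparing degrees on a fiber, their orders along this section are $\pair\nu{\alpha^\vee}$ and $-1$. So $A^v$ takes the value $\pair\nu{\alpha^\vee}$ on the section. On the preimage of a divisor of $Z$ it agrees with $A^{vs}$ at $s\nu$.

The fixed components of $Z'$ above $(\sigma,\tau)$ are of two kinds. Those in the section are copies of the fixed components of $Z$ above $(\sigma,\tau)$. The others are disjoint from the section, and are copies of those above $(\sigma,\tau s)$. In both cases the extra normal direction is trivial of weight $-\pair{\tau\alpha}b$. Now \eqref{local} gives \eqref{recy}. The proof of \eqref{recx} is the same in the variable $x$. No powers of $t$ appear there, because $\psi$ and $\eta$ are $T$-invariant.

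For the initial values write $x=uB^-$ with $u\in U$. Then $\lambda(t)x=u_tB^-$, where $u_t=\lambda(t)u\lambda(t)^{-1}$ is regular in $t\in\CC^k$. Since $O^{\id}$ is open,
\begin{equation}\label{miss}
\Gamma^v\cap\big(\{B^-\}\times\{B\}\times\CC^k\big)=\emptyset\qquad\text{for }v\ne\id .
\end{equation}
The variety $\Gamma^{\id}$ is the whole space. Near $(B^-,B,0)$ our sections have zeros and poles only on the divisors $t_j=0$. Along $t_j=0$, the identification of $L^-_\xi$ with its pull-back contributes the order $-\pair\xi{\lambda_j}$, and the Jacobian of $u\mapsto u_t$ contributes $\pair{2\rho}{\lambda_j}$. Hence
\begin{equation}\label{top}
A^{\id}(\{t_j=0\})=\mu_j-\pair\nu{\lambda_j},
\end{equation}
and the last formula follows.
\end{proof}

The same $\PP^1$-bundles determine the boundary divisors of $\Gamma^v$.

\begin{proposition}\label{vert}
Let $D$ be a prime divisor of the normalization of $\Gamma^v$ on which $t_1\cdots t_k$ vanishes. Then $A^v(D)|_{\nu=0}=\mu_j$ for some $j$.
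\end{proposition}

\begin{proof}
We use induction on $\ell(v)$, starting from \eqref{top}. Let $v\ne\id$. The image $\bar D$ of $D$ is a component of $\{t_1\cdots t_k=0\}\subset\Gamma^v$. By \eqref{miss}, it cannot be a union of $s$-lines for all $s$ in both $x$ and $y$. Say it is not a union of $s$-lines in $y$; the other case is symmetric. Then neither is $\Gamma^v$, so $vs<v$. The $s$-lines through $\bar D$ sweep out a variety of dimension $\dim\bar D+1$. Thus the preimage of $D$ in the $\PP^1$-bundle defines a divisor of the normalization of $\Gamma^{vs}$. At $\nu=0$ it has the same discrepancy as $D$, by the previous proof.
\end{proof}

\section{Normalization and the 3d duality}

Define
\[
\EE^\vee_{\sigma,\tau}(v;\nu)=\frac{E_{\sigma,\tau}(v;\nu)}
{\prod_{\beta\in\Phi_+\cap\sigma\Phi_+}\delta(\pair\beta a,h)\ \prod_{\beta\in\Phi_+\cap\tau\Phi_+}\delta(-\pair\beta b,h)} .
\]

On the side of $G$, the pair $(\sigma,\tau)$ will index a variety and $v$ a fixed point. Choose reduced words $\sigma=s_{i_1}\cdots s_{i_l}$ and $\tau=s_{j_1}\cdots s_{j_m}$, and put
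\[
\beta_r=s_{i_1}\cdots s_{i_{r-1}}\alpha_{i_r},\qquad \beta'_r=s_{j_1}\cdots s_{j_{r-1}}\alpha_{j_r}.
\]
A point of the smooth variety $\Zc_{\sigma,\tau}$ consists of
\begin{itemize}
\item a flag $f_0=g_0\in G/B_G$ and a vector in the fiber of $\bigoplus_j\Lc_{\lambda_j}$ over it;
\item flags $f_1,\dots,f_l$, with $f_r$ on the $s_{i_r}$-line through $f_{r-1}$;
\item flags $g_1,\dots,g_m$, with $g_r$ on the $s_{j_r}$-line through $g_{r-1}$.
\end{itemize}
Give the divisors $D_r=\{f_r=f_{r-1}\}$ and $D'_r=\{g_r=g_{r-1}\}$ the discrepancies
\[
A(D_r)=-\pair{\beta_r}a,\qquad A(D'_r)=\pair{\beta'_r}b,
\]
and give the divisor where the $j$-th component of the vector vanishes the discrepancy $z_j$. Form the class \eqref{class} \emph{with $h$ replaced by $-h$}. The group $G\times(\CC^*)^k$ acts, the second factor by scaling the vector. For its maximal torus take the equivariant variables $(-v\nu,\mu_1,\dots,\mu_k)$.

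Sum the contributions \eqref{local} of the fixed points with $(f_l,g_m)=(B_G,vB_G)$. Divide by $\prod\delta(\xi,-h)$, where $\xi$ runs over the tangent weights of the $G$-orbit of $(B_G,vB_G)$ at this point. Call the result $\EE_{\sigma,\tau}(v;\nu)$.

\begin{theorem}\label{3d}
For all $\sigma,\tau,v\in W$ and all dominant $\lambda_1,\dots,\lambda_k$,
\[
\EE^\vee_{\sigma,\tau}(v;\nu)=\EE_{\sigma,\tau}(v;\nu).
\]
\end{theorem}

\begin{remark}
The variables $(a,z)$ are equivariant on the left and dynamical on the right. For $(\nu,\mu)$ it is the other way around. When $k=0$ and $\sigma=\id$, the theorem compares an opposite Schubert variety of $H$ with a Schubert variety of $G$. This is the duality of \cite{RW2} in another normalization. The idea of solving a recursion for the fixed point index is taken from that paper.
\end{remark}

\begin{proof}[Proof of Theorem \ref{3d}]
For $\sigma=\tau=\id$ both sides vanish unless $v=\id$, and then both equal $\prod_j\delta(z_j,\mu_j-\pair\nu{\lambda_j})$. We proceed by induction on $\ell(\sigma)+\ell(\tau)$.

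Let $s=s_\alpha$ satisfy $\tau s>\tau$ and $vs>v$. Put $p=\pair{\tau\alpha}b$ and $n=\pair\nu{\alpha^\vee}$. For either side of the theorem, let $m_{00},m_{10},m_{01},m_{11}$ be its values at
\[
(\tau,v;\nu),\quad(\tau s,v;\nu),\quad(\tau,vs;s\nu),\quad(\tau s,vs;s\nu).
\]
We claim that in both cases
\begin{equation}\label{common}
\begin{aligned}
m_{10}&=\delta(p,n)\,m_{00}+(\wp(h)-\wp(n))\,m_{01},\\
m_{11}&=m_{00}+\delta(p,-n)\,m_{01}.
\end{aligned}
\end{equation}

For $\EE^\vee$, the denominator at $\tau$ is $\delta(-p,h)$ times the denominator at $\tau s$. So \eqref{recy}, applied at $\tau$ and at $\tau s$, reads
\[
m_{00}=\delta(-p,n)m_{01}+m_{11},\qquad m_{10}=\delta(p,n)m_{11}+(\wp(h)-\wp(p))m_{01}.
\]
Solving the first equation for $m_{11}$ and using \eqref{delta} gives \eqref{common}.

For $\EE$, all four values use the same equivariant variable $-v\nu$. The variety $\Zc_{\sigma,\tau s}$ is a $\PP^1$-bundle over $\Zc_{\sigma,\tau}$ with a section of discrepancy $p$. The $s$-line has weight $n$ at $vB_G$ and weight $-n$ at $vsB_G$. As in Proposition \ref{rec}, the sums $e_{ij}$ before division satisfy
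\[
e_{10}=\delta(n,p)e_{00}+\delta(n,-h)e_{01},\qquad e_{11}=\delta(-n,p)e_{01}+\delta(-n,-h)e_{00}.
\]
The orbit of $(B_G,vsB_G)$ is an affine line bundle over the orbit of $(B_G,vB_G)$, with fiber weight $-n$. So the denominator at $vs$ is $\delta(-n,-h)$ times the denominator at $v$. This gives \eqref{common} again.

Now let $\sigma s>\sigma$ and $sv>v$. Put $p=-\pair{\sigma\alpha}a$ and $n=\pair{v\nu}{\alpha^\vee}$, and take the values at $(\sigma,v)$, $(\sigma s,v)$, $(\sigma,sv)$, $(\sigma s,sv)$, all with the same $\nu$. The same two computations give \eqref{common}. On the side of $H$ we use \eqref{recx}. On the side of $G$ we use that a representative of $s$ moves the point $(sB_G,vB_G)$ with variable $-v\nu$ to the point $(B_G,svB_G)$ with variable $-sv\nu$. These relations determine all values from those at $\sigma=\tau=\id$.
\end{proof}

\section{The mirror cone}\label{sec:cone}

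Let $P\supset B_G$ be the parabolic subgroup of a subset $I_P\subset I$, and put $N=\dim G/P$. Let $w_P$ be the longest element of its Weyl group, and $\om=w_Pw_0$. From now on we assume the Calabi--Yau condition
\begin{equation}\label{CY}
\lambda_1+\dots+\lambda_k=\rho^\vee+w_P\rho^\vee,\qquad k\le N .
\end{equation}
Then the $\Lc_{-\lambda_j}$ descend to globally generated line bundles on $G/P$ whose product is $-K_{G/P}$. Let $X\subset G/P$ be the common zero set of general sections of them. It is smooth of dimension $d=N-k$, with trivial canonical class.

Let $Q=LU_Q\supset B$ be the parabolic subgroup of $H$ given by $I_P$. Let $Q^-$ be its opposite, and $U_L^-=L\cap U^-$. Then $\lambda(t)$ centralizes $L$, and $\om U^-\om^{-1}=U_L^-U_Q$. The \emph{mirror cone} $Y$ is the normalization of the closure of
\[
Y^\circ=\{(u,u',t)\in U^-\times U_Q\times(\CC^*)^k:\ \lambda(t)uB=u'\om B\}
\]
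in $U^-\times U_Q\times\CC^k$. It plays the role of the dual Gorenstein cone of \cite{BB}.

Let $\Delta_i$ be the highest matrix coefficient of the $i$-th fundamental representation of the simply connected cover of $H$, and let $\Delta=\prod\Delta_i$. The map $(u',t)$ identifies $Y^\circ$ with $R\times(\CC^*)^k$, where
\[
R=\{u'\in U_Q:\Delta(u'\dot\om)\ne0\}
\]
is an open Richardson variety. With $du'$ an invariant volume form on $U_Q$, put
\[
\Omega_R=\frac{du'}{\Delta(u'\dot\om)},\qquad \Omega=\Omega_R\wedge\dlog t,\qquad \mathbf t=t_1\cdots t_k,
\]
\begin{equation}\label{A}
A(D)=h(1+\ord_D\Omega)+\mu\ord_D\mathbf t .
\end{equation}
We grade $Y$ by the one-parameter subgroup with $z_j=z$ and $a=-z\rho^\vee$. By \eqref{CY}, $b=z\,w_P\rho^\vee$. Hence all weights on $U^-\times U_Q\times\CC^k$ are positive.

\begin{proposition}\label{form}
The form $\Omega_R$ is $T$-invariant. The forms $\Omega_R$ and $\Omega$ have at most simple poles on every normal birational model. The form $\mathbf t\,\Omega$ has no zeros or poles on $Y$. The function $A$ is admissible on $Y$, also for $\mu=h$. With the grading above,
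\begin{equation}\label{slice}
E(Y,A)=\EE^\vee_{w_0,\om}(w_0;0)\big|_{\mu_j=\mu}.
\end{equation}
\end{proposition}

\begin{proof}
Take a reduced word $\om=s_{j_1}\cdots s_{j_N}$. Put $\gamma_0=1$ and $\gamma_r=\gamma_{r-1}x_{j_r}(b_r)\dot s_{j_r}$, where $x_j$ parametrizes the root subgroup of $\alpha_j$. Then $u'\dot\om=\gamma_N$ defines coordinates on $U_Q$, and we may take $du'=db_1\wedge\dots\wedge db_N$. For $i\ne j_r$ we have $\Delta_i(\gamma_r)=\Delta_i(\gamma_{r-1})$. Also $\Delta_{j_r}(\gamma_r)$ equals $\pm b_r\Delta_{j_r}(\gamma_{r-1})$ plus a function of $b_1,\dots,b_{r-1}$. Telescoping,
\[
\Omega_R=\pm\bigwedge_r\dlog\Delta_{j_r}(\gamma_r).
\]
These functions are $T$-eigenfunctions, so the first two claims follow. Admissibility follows too: a divisor over $Y$ either has $\ord\mathbf t>0$, or has center meeting the smooth variety $Y^\circ$, where $\Omega$ is regular.

Identify $H/B^-$ with $H/B$ by $gB^-\mapsto gw_0B$. Then $O^{w_0}$ is the diagonal, and $\Omega^{w_0}$ is the natural trivialization of $K\otimes L_{-2\rho}$. The fixed point indexed by $(w_0,\om)$ becomes $(B,\om B,0)$. In the chart $U^-B\times U_L^-U_Q\om B\times\CC^k$, the diagonal action of $U_L^-$ identifies the normalization of $\Gamma^{w_0}$ with $U_L^-\times Y$.

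Trivialize $L_{-\rho}$ on the two cells by sections invariant under $U^-$ and $U_L^-U_Q$. Their ratio at $y$ is $\Delta(u'\dot\om)$, and pulling back the first by $\lambda(t)$ multiplies it by $\prod t_j^{\pair\rho{\lambda_j}}$. So $\Omega^{w_0}\wedge\dlog t$ becomes $\prod t_j^{\pair\rho{\lambda_j}}\,dl\wedge\Omega$, where $dl$ is a volume form on $U_L^-$. Therefore
\[
A^{w_0}(U_L^-\times D)|_{\nu=0}=h(1+\ord_D\Omega)+\sum_j\mu_j\ord_Dt_j .
\]
The local class of $U_L^-$ is exactly the denominator of $\EE^\vee_{w_0,\om}$, which proves \eqref{slice}. Finally, by Proposition \ref{vert}, every prime divisor of $Y\setminus Y^\circ$ has $\ord\Omega=-1$ and $\ord\mathbf t=1$.
\end{proof}

\begin{theorem}\label{cone}
For all dominant weights satisfying \eqref{CY},
\[
E(Y,A)\big|_{z=-h,\ \mu=h}=(-1)^d\,\vt(h)^{-2k}\el(X;h).
\]
\end{theorem}

\begin{proof}
By \eqref{slice} and Theorem \ref{3d} we have to compute $\EE_{w_0,\om}(w_0;0)$. The $G$-orbit of $(B_G,w_0B_G)$ is open, and $\Zc_{w_0,\om}$ is a homogeneous fibration over it. So $\EE_{w_0,\om}(w_0;\nu)$ is the equivariant integral of the class \eqref{class} over the fiber. The fiber is the total space of $\bigoplus\Lc_{\lambda_j}$ over a smooth projective variety $Z$ with snc divisor $\partial=\sum D_r+\sum D'_r$. This $Z$ is the usual resolution of a Richardson variety \cite[\S4.2]{Br}.

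The map $f_0$ identifies $Z\setminus\partial$ with a dense open subset of a translate of the Schubert cell of $\om^{-1}=w_0w_P$. This cell maps isomorphically onto a big cell of $G/P$. So $f_0$ induces a birational morphism $\pi:Z\to G/P$. In our grading the discrepancies of $D_r$ and $D'_r$ are $z\,n_r$ and $z\,n'_r$, where
\[
n_r=\pair{\beta_r}{\rho^\vee},\qquad n'_r=\pair{\beta'_r}{w_P\rho^\vee}.
\]
These are positive integers, since the $\beta'_r$ are the roots of $U_Q$. We claim that they are the log discrepancies of $\pi$.

If $s=s_\alpha$ is the $r$-th letter of the first word, then for every weight $\xi$ of $G$,
\[
\mathcal O(\pair\alpha\xi D_r)\cong f_{r-1}^*\Lc_{s\xi}\otimes f_r^*\Lc_{-\xi},
\]
as in the proof of Proposition \ref{rec}. The same holds for $D'_r$. The last flags of both chains are constant on $Z$, so these relations telescope to
\[
\sum n_rD_r\sim f_0^*\Lc_{-\rho^\vee},\qquad \sum n'_rD'_r\sim f_0^*\Lc_{-w_P\rho^\vee}.
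\]
Taking $\xi=-s\rho^\vee$, the relative canonical bundle of the $r$-th step twisted by $D_r$ is $f_{r-1}^*\Lc_{-\rho^\vee}\otimes f_r^*\Lc_{\rho^\vee}$. Since $K_{G/B_G}=\Lc_{2\rho^\vee}$, this gives $K_Z+\partial\sim0$. Hence
\[
K_Z-\pi^*K_{G/P}\sim\sum(n_r-1)D_r+\sum(n'_r-1)D'_r .
\]
The right side is effective. The Jacobian divisor of $\pi$ is exceptional, so it is the only effective divisor in its class. This proves the claim.

Put $h'=-h$; this is the parameter used on the side of $G$. At $z=h'$ and $\mu=-h'$, formula \eqref{push} turns our integral into
\[
\int_{G/P}\prod_x x\,\delta(x,h')\prod_j\delta\big(-h'-c_1(\Lc_{-\lambda_j}),h'\big).
\]
By \eqref{adj} this is $\vt(h)^{-2k}\el(X;-h)$.
\end{proof}

\section{Landau--Ginzburg models}

The value at $z=-h$ of an equivariant elliptic genus is Witten's elliptic genus of a Landau--Ginzburg model with a potential of weight one \cite{Wi}. Its relation to the elliptic genus of a Calabi--Yau variety was studied in \cite{GM,MZ,Li}. We need such a relation when the equations of the Calabi--Yau variety have base points and need not be transversal. We obtain it from birational invariance.

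Fix a variety with a $\CC^*$-action, up to equivariant birational equivalence. Suppose we are given on it
\begin{itemize}
\item an invariant rational top form $\Omega$ with at most simple poles on every normal model;
\item a homogeneous rational function $\mathbf t$;
\item a rational function $F$ of weight one.
\end{itemize}
Define $A$ by \eqref{A}. A \emph{tame model} is a smooth equivariant model $Z$, projective over a vector space with positive weights, together with an invariant snc divisor $\partial$, such that:
\begin{enumerate}
\item $\partial$ supports the divisors of $\Omega$ and $\mathbf t$;
\item $F$ is regular on $Z$, and its restriction to any stratum of $(Z,\partial)$ has no critical points outside the fiber $Z_0$ over the origin.
\end{enumerate}

\begin{theorem}\label{LG}
Let $Z$ and $Z'$ be tame models. If $A$ is admissible on $Z$, then it is admissible on $Z'$, and
\[
E(Z,A)|_{z=-h}=E(Z',A)|_{z=-h}.
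\]
\end{theorem}

The birational map $Z\dashrightarrow Z'$ need not be proper, so \eqref{push} does not apply to it.

\begin{proof}
We first make $F$ proper. Put
\[
V=\{(p,\epsilon,w)\in Z\times\CC\times\CC:\ F(p)=\epsilon w,\ (p,\epsilon)\notin Z_0\times\{0\}\}.
\]
Let $\widehat Z$ be the quotient of $V$ by the action $g(p,\epsilon,w)=(gp,g\epsilon,w)$. Since the weights are positive, the stabilizers are finite, the geometric quotient exists, and $w:\widehat Z\to\CC$ is projective. The open set $\epsilon\ne0$ is $Z$, and $w=F$ there. The original action extends by $(gp,\epsilon,gw)$. We call $\{\epsilon=0\}$ the divisor at infinity.

Consider a point of $V$ with $\epsilon=0$. By tameness there are local coordinates $F,y_2,\dots,y_n$ at $p$ in which the components of $\partial$ are among the $\{y_i=0\}$. Then $w,\epsilon,y_2,\dots,y_n$ are local coordinates on $V$. \'Etale locally, $\widehat Z$ is the quotient of a smooth slice $\Sigma\subset V$ by a finite group. We draw two conclusions.

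(a) \emph{Near each point at infinity there is a vector field $\partial_w$, tangent to $\partial$ and to the divisor at infinity, with $\partial_w(w)=1$.} Indeed, $w$ is invariant and is a submersion on all strata of $V$, hence on all strata of $\Sigma$. Choose such a field on $\Sigma$ and average it over the finite group.

(b) \emph{A divisor $D$ over $\widehat Z$ centered at infinity has $1+\ord_D\Omega>0$.} Indeed, $dF\wedge\dlog\epsilon=dw\wedge d\epsilon$ on $V$. So the invariant form $\Omega\wedge\dlog\epsilon$ has at most simple poles along $\partial$ and none along $\epsilon=0$. The same then holds for the pull-back of $\Omega$ from $\widehat Z$ to $\Sigma$. Thus $\Omega/\epsilon$ has at most simple poles on an snc divisor of $\Sigma$, hence on every model over $\Sigma$. This gives $1+\ord\Omega\ge\ord\epsilon>0$ for divisors over $\Sigma$ centered at infinity. Passing to a finite quotient divides $1+\ord\Omega$ by the ramification index.

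By (b), $A$ is admissible on $\widehat Z$. The varieties $\widehat Z$ and $\widehat Z'$ are birational and projective over $\CC$ through the same function $F$. So they have a common equivariant resolution. Hence $A$ is admissible on $\widehat Z'\supset Z'$, and $E(\widehat Z,A)=E(\widehat Z',A)$ by \eqref{push}.

It remains to show that $E(\widehat Z,A)-E(Z,A)$ vanishes at $z=-h$, and likewise for $Z'$. Take a functorial log resolution of $\widehat Z$. Its fixed locus over $Z$ is compact, so the difference is the sum in \eqref{local} over the fixed components $C$ at infinity. Such a $C$ lies in $\{w=0\}$. The fields in (a) lift to the resolution, so near $C$ this hypersurface is smooth and transversal to all strata. Its normal bundle is trivial of weight $z$. Hence the contribution of $C$ is $\delta(z,h)$ times its contribution as a fixed component of $\{w=0\}$.

In the latter contribution, the denominator $\delta(D_i,h)$ of a divisor $D_i\supset C$ cancels against a tangent factor of \eqref{class}. The other $D_i$ have weight zero on $C$. So the poles in $z$ lie only over torsion points of the elliptic curve. Since $\delta(-h,h)=0$, the product vanishes at $z=-h$.
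\end{proof}

We return to the mirror cone. Let $\mathcal D=I\sqcup\{m':m\in I\setminus I_P\}$. For $i\in I$, let $\varphi_i(u)$ be a nonzero homomorphism $U^-\to\CC$ that vanishes on all root subgroups except that of $-\alpha_i$. The simple roots of $U_L^-U_Q=w_PUw_P$ are the $w_P\alpha_i$. For $m\notin I_P$, let $\varphi_{m'}(u')$ be the analogous homomorphism of this group for the root $w_P\alpha_m$. The functions $\varphi_i$ $(i\in\mathcal D)$ and $t_j$ have weight one on $Y$. Put
\[
F=\sum_{i\in\mathcal D}c_i\varphi_i-\sum_{j=1}^k\kappa_jt_j ,
\]
with general complex coefficients $c_i,\kappa_j$. On $R=\{t_1=\dots=t_k=1\}$, the first sum is Rietsch's superpotential \cite{Ri}, up to the $T$-action and the exchange of $B$ and $B^-$.

\begin{proposition}\label{tame}
A functorial log resolution $Z$ of $(Y,Y\setminus Y^\circ)$ is a tame model.
\end{proposition}

\begin{proof}
Where $F\ne0$, the vector field of the grading is tangent to the strata and does not annihilate $F$. Where $F=0$ but some $\varphi_i$ or $t_j$ is nonzero, there are no critical points, by Bertini's theorem on each stratum. So it suffices to treat points $(u,u',0)\ne(1,1,0)$. At each we find a vector field on $Y$ that annihilates all $t_j$ but not $F$. The argument adapts the familiar fact that a Whittaker character is transversal to Schubert cells; compare \cite{NT}.

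Put $\chi=\sum_{i\in I}c_i\varphi_i$. Extend $\sum c_{m'}\varphi_{m'}$ from $U_Q$ to the character $\chi'$ of $U_L^-U_Q$ that equals $-\chi$ on $U_L^-$. On the chart $U_L^-\times Y$ of the graph, $\chi+\chi'$ is $U_L^-$-invariant, so it is pulled back from $Y$. Vector fields on this chart project to vector fields on $Y$.

For $\xi\in\operatorname{Lie}H$ the field $(\xi,\Ad_{\lambda(t)}\xi)$ is tangent to the graph and annihilates the $t_j$. For root vectors of $\mathfrak u_Q^-$ we rescale it by a monomial in $t$ to make it regular. At $t=0$ these fields become
\[
(\xi,0)\ \ (\xi\in\mathfrak u_Q),\qquad(0,\xi)\ \ (\xi\in\mathfrak u_Q^-),\qquad(\xi,\xi)\ \ (\xi\in\mathfrak l).
\]
Under the Killing form, $\chi$ and $\chi'$ correspond to regular nilpotent elements $e\in\mathfrak u$ and $e'\in\Ad_\om\mathfrak u$. Their components in $\mathfrak l$ satisfy $e'_{\mathfrak l}=-e_{\mathfrak l}$. The derivative of $\chi+\chi'$ along $(\xi,\xi')$ is $(\Ad_ue,\xi)+(\Ad_{u'}e',\xi')$. If it vanishes on all the fields above, then
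\[
\Ad_ue\in\mathfrak q,\qquad\Ad_{u'}e'\in\mathfrak q^-,\qquad(\Ad_ue)_{\mathfrak l}+(\Ad_{u'}e')_{\mathfrak l}=0 .
\]
A regular nilpotent element lies in a unique Borel subalgebra. So the first condition gives $\Ad_u\mathfrak b\subset\mathfrak q$, that is, $u\in Q\cap U^-=U_L^-$. Since $\Ad_\om\mathfrak b\subset\mathfrak q^-$, the second gives $u'\in Q^-\cap U_Q=\{1\}$. The third then says that $u\in U_L^-$ centralizes the regular nilpotent element $e_{\mathfrak l}$ of $\mathfrak l$. Hence $u=1$.
\end{proof}

\section{The main theorem}

Attach dominant weights to the elements of $\mathcal D$ by
\[
\lambda^{(i)}=\sum_{m\notin I_P}\pair{w_P\alpha_m}{\varpi_i}\,\varpi_m\quad(i\in I),\qquad
\lambda^{(m')}=\varpi_m\quad(m\notin I_P).
\]
Their sum is $\rho^\vee+w_P\rho^\vee$. (They are the classes of the components of the anticanonical divisor of $G/P$ studied in \cite{KLS}; we will not use this.) A \emph{nef partition} is a partition $\mathcal D=J_1\sqcup\dots\sqcup J_k$ with $k\le N$. Put
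\[
\lambda_j=\sum_{i\in J_j}\lambda^{(i)},\qquad F_j=\sum_{i\in J_j}c_i\varphi_i .
\]
Let $X\subset G/P$ be the complete intersection of Section \ref{sec:cone}, and let
\[
X^\circ=\{F_1=\kappa_1,\dots,F_k=\kappa_k\}\subset R,\qquad
\Omega_X=\operatorname{Res}\frac{\Omega_R}{\prod_j(F_j-\kappa_j)} .
\]
On $R$, the argument $u$ of $\varphi_i$ is determined by $uB=u'\om B$. We allow $X$ and $X^\circ$ to be disconnected or empty, as already happens for products of projective spaces.

\begin{theorem}\label{main}
For every $G/P$, every nef partition and general coefficients $c_i,\kappa_j$, the variety $X^\circ$ is dense and open in a normal projective variety $X^\vee$ such that
\begin{enumerate}
\item $X^\vee$ has canonical singularities, and $\Omega_X$ trivializes its canonical sheaf;
\item $\Ell(X^\vee)=(-1)^d\Ell(X)$.
\end{enumerate}
\end{theorem}

\begin{remark}
By \eqref{push}, part (2) holds for every projective birational model of $X^\circ$ with canonical singularities and trivial canonical class. When the elliptic curve degenerates, $\Ell$ specializes to the stringy $E$-function at $(y,1)$ \cite{BL2}. So $E_{\rm st}(X^\vee;y,1)=(-1)^dE(X;y,1)$, and the stringy Euler number of $X^\vee$ is $(-1)^d$ times the Euler number of $X$. We make no claim about individual Hodge numbers.
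\end{remark}

\begin{remark}
For Grassmannians, Lagrangian Grassmannians and full flag varieties, every $\lambda^{(i)}$ is a fundamental weight. In these cases every decomposition \eqref{CY} into nonzero dominant weights comes from a nef partition.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
Let $S\cong(\CC^*)^k$ be the subtorus of $T\times(\CC^*)^k$ given by
\[
a=-\sum_jz_j\sum_{i\in J_j\cap I}\varpi_i .
\]
Its diagonal is our grading. For $i\in J_j\cap I$, the function $\varphi_i$ has weight $-\pair{\alpha_i}a=z_j$. For $m'\in J_j$, the function $\varphi_{m'}$ has weight $\pair{w_P\alpha_m}b=z_j$, by the definition of the $\lambda^{(i)}$. Identify $Y^\circ$ with $R\times(\CC^*)^k$ through the action of $S$ on $R$. In these coordinates
\[
F=\sum_jt_j(F_j-\kappa_j),\qquad\Omega=\Omega_R\wedge\dlog t,
\]
where $F_j$ is now a function on $R$. The second formula uses the $T$-invariance of $\Omega_R$.

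\smallskip
\emph{A second tame model.} Let $\bar R$ be a smooth projective compactification of $R$, with snc boundary $\sum D_i$, on which each $F_j$ extends to a morphism to $\PP^1$. Put $M_j=F_j^*\mathcal O(1)$, and let $q_j$ be its section vanishing on the poles of $F_j$. The sections $q_j$ and $r_j=(F_j-\kappa_j)q_j$ generate $M_j$. For general $\kappa_j$, the divisors $\{r_j=0\}$ are transversal to each other and to all strata. Their intersection $\widetilde X$ is a smooth compactification of $X^\circ$.

Let $Z'$ be the total space of $\bigoplus M_j^{-1}$. Sections of $M_j$ are functions of weight one on $Z'$, and $(q_j,r_j)_j:Z'\to\CC^{2k}$ is projective. Setting $t_j=q_j$ makes $Z'$ a birational model of $Y$, with $F=\sum r_j$. Let $\partial$ consist of the preimages of the $D_i$ and the $k$ coordinate subbundles of corank one.

Consider a point off the zero section, and let $J$ index its nonzero fiber coordinates. If $F$ is critical on its stratum, then the sections $r_j$, $j\in J$, vanish at its image in $\bar R$, and their differentials are linearly dependent on the stratum there. This contradicts transversality. So $Z'$ is tame.

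\smallskip
\emph{The elliptic genus.} By Propositions \ref{form} and \ref{tame}, Theorem \ref{LG} applies. On $Z'$, the function $A$ takes the value $\mu$ on the coordinate subbundles. On the preimage of $D_i$ it takes the value
\[
h\,(1+\ord_{D_i}\Omega_R)+\mu\sum_j\ord_{D_i}q_j .
\]
The two coefficients are nonnegative integers, and by admissibility they are not both zero. Their sum is $1+\ord\Omega_X$ along $D_i\cap\widetilde X$, because $\Omega_X$ is the residue of $\Omega_R\prod q_j/\prod r_j$. Hence \emph{$\Omega_X$ is holomorphic on $\widetilde X$}.

Let $A_X=h(1+\ord\Omega_X)$. Localizing to the zero section and using \eqref{adj}, we get
\[
E(Z',A)\big|_{z=-h,\ \mu=h}=\vt(h)^{-2k}\int_{\widetilde X}\Ec(\widetilde X,A_X).
\]
Theorems \ref{LG} and \ref{cone} now give
\begin{equation}\label{final}
\int_{\widetilde X}\Ec(\widetilde X,A_X)=(-1)^d\el(X;h).
\end{equation}

\smallskip
\emph{The Calabi--Yau model.} We treat each connected component $X^\circ_0$ of $X^\circ$ separately. The functions $t_j(F_j-\kappa_j)$ are regular on $Y$. Put $V_0=Y$. Let $V_j$ be the normalization of the component of the zero set of the $j$-th function on $V_{j-1}$ that contains $X^\circ_0\times(\CC^*)^k$.

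The form $\mathbf t\,\Omega$ has no zeros on $V_0$, by Proposition \ref{form}. We use adjunction in the following form \cite[Prop.~4.5]{K2}. Suppose a rational top form on a normal variety has no zeros, and has a simple pole along a prime divisor. Then its residue has no zeros on the normalization of that divisor, because the different is effective. Applying this $k$ times, $\Omega_X\wedge\dlog t$ has no zeros on $V_k$.

The torus $S$ acts on the normal affine variety $V_k$. Define
\[
X^\vee_0=\operatorname{Proj}\bigoplus_{m\ge0}\CC[V_k]_{(m,\dots,m)} .
\]
This is a normal projective variety, and its open subset $\mathbf t\ne0$ is $X^\circ_0$. Let $D$ be a prime divisor of $X^\vee_0$, with local equation $y_1$. Near its generic point write
\[
\Omega_X=y_1^{\,n}\,g\,\dlog y_1\wedge\dots\wedge\dlog y_d ,
\]
where $g,y_2,\dots,y_d$ are units. Since $\Omega_X$ is holomorphic on $\widetilde X$, it is holomorphic on every smooth model. So $n\ge1$.

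The quotient map from the semistable locus of $V_k$ to $X^\vee_0$ is surjective. Hence some prime divisor $D'$ of $V_k$ dominates $D$. A wedge of logarithmic differentials has at most a simple pole along $D'$, so
\[
0\ge\ord_{D'}(\Omega_X\wedge\dlog t)\ge n\ord_{D'}y_1-1 .
\]
Thus $n=1$, and $\Omega_X$ has no zeros or poles on $X^\vee_0$. Since it is holomorphic on a resolution, the singularities are canonical. Let $X^\vee$ be the disjoint union of the $X^\vee_0$. This proves (1).

The log discrepancy function of $X^\vee$ is $1+\ord\Omega_X$. By \eqref{push}, the left side of \eqref{final} is therefore $\el(X^\vee;h)$. This proves (2).
\end{proof}

\section{Example: the full flag variety of ${\rm Spin}(5)$}

Let $G={\rm Spin}(5)$ and $P=B_G$, so that $N=4$ and $H$ is the adjoint symplectic group of rank two. Its subgroup $U$ consists of the matrices
\[
u'=\begin{pmatrix}1&p&r&w\\0&1&q&r-pq\\0&0&1&-p\\0&0&0&1\end{pmatrix}.
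\]
The flag $u'w_0B$ is spanned by the last two columns. Up to signs, $\Delta_1=w$ and $\Delta_2=qw-r^2+pqr$, and on $R=\{\Delta_1\Delta_2\ne0\}$ we have
\[
\varphi_1=\frac{r-pq}{w},\qquad\varphi_2=\frac{w+pr}{qw-r^2+pqr},\qquad\varphi_{1'}=p,\qquad\varphi_{2'}=q .
\]

For $k=1$, the variety $X$ is an anticanonical threefold in $G/B_G$. Its Euler number is
\[
\int_{G/B_G}(c_1c_3-c_1^2c_2)=56-192=-136,
\]
where the $c_i$ here are the Chern classes of $G/B_G$. By Theorem \ref{main}, a general level set of a general linear combination of the four functions compactifies to a Calabi--Yau threefold with stringy Euler number $136$.

For $k=4$ we have $d=0$, and the theorem can be checked by hand. The set $X$ consists of $\int\varpi_1^2\varpi_2^2=2$ points. On the mirror side all four functions take fixed general values. This fixes $p$ and $q$, and the equation for $\varphi_1$ makes $r$ an affine function of $w$. The equation for $\varphi_2$ is then quadratic in $w$, with both roots in $R$. So $X^\vee$ also consists of two points.

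\end{document}
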